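\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Trel}{T_{\mathrm{rel}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Long time limits of the Fredrickson-Andersen model]{Stationary Measures and Long Time Limits of the Fredrickson-Andersen Model on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

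In the Fredrickson-Andersen $2$-spin facilitated model (FA2f), each site of $\Z^d$ is infected or healthy, and may resample its state only while two of its neighbors are infected. It was proposed in \cite{FA} to describe a liquid near the glass transition, and is the basic cooperative example among Kinetically Constrained Models (KCM). The model is reversible with respect to a product measure, but it has uncountably many other equilibria. Indeed, the dynamics conserves the set of sites that Bootstrap Percolation would eventually infect.

Much is known about the process started from the product measure, both on the homogeneous lattice (e.g., \cite{CMRT,HMT,HT}) and in a polluted environment \cite{SS}. Far less is known about other initial states. Convergence from other product measures was proved for all KCM when the infection density is close to $1$ \cite{HfT}, while the results valid at low density mainly concern oriented models (see \cite[Chapter 7]{HT} and \cite{Chl}). Even the stationary measures have not been identified. Martinelli, Shapira and Toninelli \cite[Conjecture 3]{MST} conjectured that they are mixtures of the product measure conditioned on the outcome of bootstrap percolation. They proved this for the East model and for several one dimensional models. Their general tool, the entropy method of Holley and Stroock \cite{Hol,HS}, gives detailed balance for KCM in dimension one or under translation invariance.

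We prove this conjecture for FA2f, in every dimension and at every density. We also show that the process converges from \emph{every} initial configuration, and that each trajectory settles in a single one of these equilibria. Both results come from showing that free energy stored far away cannot be brought to the origin, however long one waits.

\section{Model, notation and main results}

Fix $d\ge2$ and $q\in(0,1)$. We identify a configuration with its set $\eta\subseteq\Z^d$ of infected sites. Under the product measure $\mu$ each site is infected with probability $q$, and $\mu_x$, $\Var_x$ denote the mean and variance in the state of the site $x$. The constraint $c_x(\eta)$ is $1$ if $x$ has at least two infected neighbors, and $0$ otherwise. Every site carries a Poisson clock of rate $1$ and a sequence of coins. If $c_x=1$ when the clock of $x$ rings, the site becomes infected with probability $q$ and healthy otherwise. The resulting process $\eta(t)$ has generator
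\[
\LL f=\sum_x c_x\,(\mu_xf-f),
\]
and $\PP_\eta,\EE_\eta$ refer to the process started at $\eta$. A box is a product of $d$ intervals, finite unless stated otherwise, and $\Lambda_n=[-n,n]^d$. The constants $c,C>0$ depend only on $d$ and $q$.

Bootstrap percolation repeatedly infects all sites with $c_x=1$. Its final state is the \emph{closure} $[\eta]$, and $\beta$ is \emph{stable} if $[\beta]=\beta$. The closure of a connected set is the smallest (possibly infinite) box containing it. Hence the connected components of a stable set are boxes at mutual $\ell^1$ distance at least $3$ (see \cite{AL}). A finite box $A$ is \emph{spanned} if $[\eta\cap A]=A$, and we call this event $S_A$.

\begin{defn}\label{def:mubeta}
For a possibly infinite box $A$, the measure $\mu^A$ on configurations in $A$ is defined as follows.
\begin{enumerate}
\item If $A$ is finite, $\mu^A=\mu(\cdot\,|\,S_A)$.
\item If exactly one side of $A$ is infinite, $\mu^A$ is the infinite volume limit of $\mu$ conditioned on having no two consecutive healthy cross sections, and no healthy cross section at an end of $A$.
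\item If at least two sides of $A$ are infinite, $\mu^A=\mu$.
\end{enumerate}
For a stable set $\beta$, the measure $\mu^\beta$ is the product of $\mu^A$ over the components $A$ of $\beta$, all other sites being healthy.
\end{defn}

Lemma \ref{lem:limits} below shows that $\mu^\beta$ is the natural meaning of $\mu$ conditioned on $\{[\eta]=\beta\}$.

\begin{thm}\label{thm:stat}
A probability measure is stationary for FA2f on $\Z^d$ if and only if it equals $\int\mu^\beta\,\lambda(\mathrm d\beta)$ for a probability measure $\lambda$ on stable sets. In particular, every stationary measure is reversible.
\end{thm}

\begin{thm}\label{thm:conv}
Start FA2f on $\Z^d$ from any configuration $\eta$. There is a random stable set $\beta_\infty\subseteq[\eta]$, determined by the trajectory, such that for every local function $f$, as $t\to\infty$,
\[
\EE_\eta f(\eta(t))\to\EE_\eta\big[\mu^{\beta_\infty}(f)\big]
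\qquad\text{and}\qquad
\frac1t\int_0^tf(\eta(u))\dd u\to\mu^{\beta_\infty}(f)\ \text{ in probability}.
\]
\end{thm}

Reversibility alone does not imply that such limits exist: the symmetric exclusion process oscillates forever from suitable initial states. To rule this out we must control the influence of distant regions at all times. KCM are not attractive, and the finite speed of propagation says nothing once the time exceeds the distance; the same obstacle is met in \cite{SS}. There is also a concrete mechanism to exclude. Frozen regions store free energy, and a wave of activity might spend it on healing a region that had already reached equilibrium. The next theorem shows that this is very unlikely.

\begin{thm}\label{thm:island}
There is $a=a(d)>0$ such that the following holds for large $n$. Suppose that $\eta(0)\cap\Lambda_n$ has law $\mu$, the rest of $\eta(0)$ being arbitrary. Then every event $E$ depending on the sites of $\Lambda_{n^a}$ satisfies
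\[
\sup_{t\ge0}\big|\PP(\eta(t)\in E)-\mu(E)\big|\le e^{-n^a}.
\]
\end{thm}

As an application we identify the limit for initial laws $\nu$ of \emph{finite energy}. This means that for some $p>0$, the conditional probability that a site is infected, given all other sites, always lies in $[p,1-p]$.

\begin{cor}\label{cor:quench}
If the initial law is translation invariant and has finite energy, then $\beta_\infty=\Z^d$ almost surely, and the law of $\eta(t)$ converges to $\mu$.
\end{cor}

Most of the argument applies to other constraints. Let each $c_x$ be an increasing $\{0,1\}$-valued function of the neighbors of $x$, possibly depending on $x$. This includes FA$k$f in any polluted environment, where an immune site has $c_x=0$ and is ignored by its neighbors. For a box $B$ let $c_x^B(\eta)=c_x(\eta\cap B)$, so that $\LL^B=\sum_{x\in B}c^B_x(\mu_x-1)$ is the dynamics with healthy boundary conditions. This chain is reducible. Let $\Pi_B$ be the conditional expectation under $\mu$ given its irreducible component and the configuration outside $B$. Let $\Trel(B)$ be the largest relaxation time of a component, that is, the least constant such that for all $g$
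\[
\mu\big((g-\Pi_Bg)^2\big)\le\Trel(B)\sum_{x\in B}\mu\big(c^B_x\Var_xg\big).
\]

\begin{thm}\label{thm:general}
Assume that
\begin{equation}\tag{H}
\max_{B\subseteq\Lambda_n}\Trel(B)\le n^{o(1)}\qquad\text{as }n\to\infty.
\end{equation}
Then every stationary measure is reversible, the law of $\eta(t)$ converges weakly for every initial law, and the conclusion of Theorem \ref{thm:island} holds.
\end{thm}

\begin{rem}
Without constraints there is a single component, and a uniform spectral gap yields a logarithmic Sobolev inequality \cite{SZ}. That route is closed for KCM. Theorem \ref{thm:general} can be seen as a substitute which allows infinitely many equilibria.
\end{rem}

\begin{rem}
We do not prove that $\beta_\infty=[\eta]$ for every $\eta$. The closure is conserved at finite times, but part of it might be lost in the limit. We also verify (H) only for FA2f without pollution.
\end{rem}

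Sections \ref{sec:prep}--\ref{sec:long} prove Theorem \ref{thm:general}. Section \ref{sec:box} verifies (H) for FA2f, which gives Theorem \ref{thm:island}, and Section \ref{sec:lattice} contains the remaining proofs.

\section{Preparation}\label{sec:prep}

In Sections \ref{sec:prep}--\ref{sec:long} the constraints are general and (H) is assumed. Norms are taken with respect to $\mu$, and $\|\cdot\|=\|\cdot\|_2$.

The operators $Q_x=c_x(1-\mu_x)$ and $P_x=1-Q_x$ are orthogonal projections, with $\|Q_xg\|^2=\mu(c_x\Var_xg)$. A ring at $x$ acts on densities by $P_x$, which also contracts $L^1$. The operators of non-adjacent sites commute. Let $B^\circ$ be the set of sites of $B$ with all their neighbors in $B$. We have $c^B_x\le c_x$, with equality on $B^\circ$. So for $B'\subseteq B$ and $x\in B^\circ$,
\begin{equation}\label{eq:proj}
\begin{gathered}
\Pi_{B'}\Pi_B=\Pi_B,\qquad P_x(h\,\Pi_Bg)=(\Pi_Bg)\,P_xh,\\
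\|g-\Pi_Bg\|^2\le\Trel(B)\sum_{y\in B}\|Q_yg\|^2 .
\end{gathered}
\end{equation}

All scales are powers of one large integer $m$:
\[
s=m^7,\qquad r=m^8,\qquad k=r^{d+1},\qquad N=m^2k,\qquad m^K=N^{d+2},
\]
where the last equality defines $K=K(d)$. By (H), for large $m$ every box $B\subseteq\Lambda_{2N}$ has $\Trel(B)\le m$. We write $\eps_m$ for any quantity bounded by $Ce^{-cm^2}$. This notation absorbs powers of $m$ and factors $e^m$.

A \emph{chain} is a sequence of rings at increasing times, consecutive ones being at adjacent sites. During a time $\tau$, the probability that a chain of $j\ge15d\tau$ rings ends at a given site is at most $(2d\tau)^j/j!\le e^{-j}$. Discrepancies between processes with the same clocks and coins travel only along chains. This is what we mean by the finite speed of propagation.

It will be important to let an adversary choose the boundary condition.

\begin{defn}
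Let $V$ be a box. A \emph{$V$-process} is a process on configurations in $V$ which follows the usual update rule, the constraints being evaluated with an arbitrary predictable boundary condition. Its initial law is arbitrary. The filtration $(\mathcal F_t)$ may carry extra randomness, provided the clocks and coins of $V$ after time $t$ are independent of $\mathcal F_t$.
\end{defn}

The process on $\Z^d$ is a $V$-process for every $V$. Time shifts and mixtures of $V$-processes are $V$-processes, and their restrictions to a box $V'\subseteq V$ are $V'$-processes.

\begin{lem}\label{lem:value}
Let $\phi,\rho$ be functions of the configuration in $V$, and set
\[
v(t,\sigma)=\sup\EE\Big[\phi(\eta(t))+\int_0^t\rho(\eta(u))\dd u\Big],
\]
the supremum being over $V$-processes started at $\sigma$. The supremum is attained, and $\LL v+\rho\le\partial_tv$ for every configuration outside $V$.
\end{lem}

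\begin{proof}
This is the usual dynamic programming argument. Write $\LL_\xi$ for the generator in $V$ with boundary condition $\xi$. The equation $\partial_tv=\rho+\max_\xi\LL_\xi v$, $v(0)=\phi$, is a finite Lipschitz system, so it has a unique $C^1$ solution. For this solution, $v(t-u,\eta(u))+\int_0^u\rho$ is a supermartingale in $u$ for every $V$-process. It is a martingale when the maximizing $\xi$ is always used.
\end{proof}

For a $V$-process and $\Lambda_n\subseteq V$, let $f_n=f_n(t)$ be the density of $\eta(t)\cap\Lambda_n$ with respect to $\mu$. We measure its entropy and entropy production by
\[
H_n=\mu(f_n\log f_n),\qquad D_{y,n}=\big\|Q_y\sqrt{f_n}\big\|^2,\qquad D_n=\sum_{y\in\Lambda_{n-1}}D_{y,n}.
\]
Since $(\sqrt a-\sqrt b)^2$ is convex in $(a,b)$, the quantity $D_{y,n}$ increases with $n$, and
\begin{equation}\label{eq:poinc}
\big\|\sqrt{f_n}-\Pi_{\Lambda_n}\sqrt{f_n}\big\|^2\le\Trel(\Lambda_n)\,D_{n+1}.
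\end{equation}
From $\log f_n\le C|\Lambda_n|$ and $(\sqrt{f_n}-1)^2\le|f_n-1|$ we also get
\begin{equation}\label{eq:trivial}
H_n+D_n\le C|\Lambda_n|\,\|f_n-1\|_1 .
\end{equation}

\begin{lem}\label{lem:smooth}
Let $\phi$ be a $[0,1]$-valued function of the configuration in $\Lambda_m$. Put $B=\Lambda_r$, $\bar\phi=e^{s\LL^B}\phi$ and $\psi=e^{s\LL^B}\LL\phi$. Then $|\LL\bar\phi-\psi|\le\eps_m$, and every $\Lambda_{2N}$-process satisfies the following.
\begin{enumerate}
\item Given $\mathcal F_t$, the conditional means of $\phi(\eta(t+s))$ and $\LL\phi(\eta(t+s))$ are within $\eps_m$ of $\bar\phi(\eta(t))$ and $\psi(\eta(t))$.
\item If $\chi$ depends on $B$ and $0\le\chi\le|\psi|$, then
\[
\EE\chi(\eta(t))\le2m\|\chi\|_\infty D_{r+1}(t)+\eps_m.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We have $\LL\phi=\LL^B\phi$, so $\psi=\LL^B\bar\phi$. By the finite speed of propagation, flipping a site of $B\setminus B^\circ$ changes $\bar\phi$ by at most $\eps_m$. This gives the first statement, and (1) holds for the same reason.

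On each component of $\LL^B$ the function $\LL\phi$ has mean zero. Hence $\Pi_B|\psi|\le|\Lambda_m|e^{-s/m}\le\eps_m$. With $g=\sqrt{f_r(t)}$ and $\bar g=\Pi_Bg$,
\[
\mu(g^2\chi)\le2\mu\big(\bar g^2\,\Pi_B|\psi|\big)+2\|\chi\|_\infty\|g-\bar g\|^2,
\]
and (2) follows from \eqref{eq:poinc}.
\end{proof}

\section{Entropy production near the origin}

The entropy of a box can only increase through its boundary, at a rate governed by the currents $Q_xf_{n+1}$. The Cauchy-Schwarz inequality bounds a current by the square root of the entropy production. The key step is a bound which is \emph{linear} in the entropy production, measured nearby and slightly earlier.

\begin{lem}\label{lem:current}
For every $\Lambda_{2N}$-process, $n\le N-r$, $x\in\Lambda_n$ and $t\ge s$,
\[
\|Q_xf_{n+1}(t)\|_1\le2m\sum_{y\in x+\Lambda_{r-1}}D_{y,n+r}(t-s)+\eps_m .
\]
\end{lem}

\begin{proof}
Let $f=f_{n+r}(t-s)$. Let $\Gamma$ be the transition operator, over time $s$, of the dynamics that updates only the sites of $\Lambda_{n+r-1}$. By the finite speed of propagation, $f_{n+1}(t)$ is within $\eps_m$ in $L^1$ of the marginal of $\Gamma f$ on $\Lambda_{n+1}$. Taking this marginal commutes with $Q_x$, so it suffices to bound $\|Q_x\Gamma f\|_1$.

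For $0\le j\le J=m^5$ set $B_j=x+\Lambda_{r-1-15dm^2j}$ and $\Pi_j=\Pi_{B_j}$. With $g=\sqrt f$ and $\bar g=\Pi_0g$, write
\[
f=(g-\bar g)^2+f',\qquad f'=\bar g\,(2g-\bar g).
\]
By \eqref{eq:proj} the first summand has $L^1$ norm at most $m\sum_{y\in B_0}D_{y,n+r}(t-s)$. Since $Q_x\Gamma$ has norm at most $2$ on $L^1$, this accounts for the main term. It remains to show that $\|Q_x\Gamma f'\|_1\le\eps_m$. Note that $\|f'\|_1\le2$.

Condition on the clocks. Then $\Gamma$ is replaced by the product of $P_y$ over all rings, later rings standing to the left. Cut the time into periods $j=0,\dots,J-1$ of length $m^2$. A ring of period $j$ is \emph{relevant} if it starts a chain within that period which ends in $B_{j+1}$; this includes all rings in $B_{j+1}$. Outside an event of probability $\eps_m$, in every period $j$ the relevant rings lie in $B_j^\circ$, and each site of $B_0$ rings between $1$ and $3m^2$ times. Assume that this is the case.

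An irrelevant ring of period $j$ is not adjacent to a later relevant ring of the same period. It lies outside $B_{j+1}$, so it is not adjacent to $x$ or to a relevant ring of a later period either. We may therefore move all irrelevant operators to the left of $Q_x$, and then drop them because they contract $L^1$. Let $R_j$ be the product over the relevant rings of period $j$, and $R=R_{J-1}\cdots R_0$. By \eqref{eq:proj}, what is left is
\begin{equation}\label{eq:cone}
\|Q_xRf'\|_1=\|2\bar g\,Q_xRg\|_1\le2\|Q_xRg\| .
\end{equation}

We now borrow the proof of the detectability lemma \cite{AALV,AAV}. Write $R_j=P_{z_l}\cdots P_{z_1}$. For a function $h$ let $h_i=P_{z_i}\cdots P_{z_1}h$ and $\Delta_i=\|h_i-h_{i-1}\|$, so that $\sum_i\Delta_i^2=\|h\|^2-\|R_jh\|^2$. Fix $z\in B_{j+1}$. The norm $\|Q_zh_i\|$ vanishes right after a ring at $z$. A ring at a neighbor of $z$ increases it by at most $\Delta_i$, and other rings do not increase it. There are at most $6dm^2$ rings at neighbors of $z$, so Cauchy-Schwarz gives
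\[
\sum_{z\in B_{j+1}}\|Q_zR_jh\|^2\le12d^2m^2\big(\|h\|^2-\|R_jh\|^2\big).
\]
Together with \eqref{eq:proj} and $\|(1-\Pi_{j+1})R_jh\|\le\|R_jh\|$, this yields
\[
\|(1-\Pi_{j+1})R_jh\|^2\le(1-cm^{-3})\|h\|^2 .
\]
Since $(1-\Pi_{j+1})R_j\Pi_j=0$, we may replace $h$ on the right by $(1-\Pi_j)h$ and iterate. Thus $\|(1-\Pi_J)Rg\|^2\le(1-cm^{-3})^{m^5}\le\eps_m$. Finally $Q_x\Pi_J=0$, so \eqref{eq:cone} is at most $\eps_m$.
\end{proof}

\begin{prop}\label{prop:entropy}
Every $\Lambda_{2N}$-process satisfies
\[
\int_0^{e^m}D_{r+1}(t)\dd t\le CsN^{d+1}.
\]
If its initial law is $\mu$, the integral is at most $\eps_m$.
\end{prop}

\begin{proof}
We may assume that all densities are bounded away from zero, by mixing in a stationary process with a small weight that we then send to $0$. For $n\le N$, as in \cite{Hol,HS},
\[
H_n'=-\sum_{x\in\Lambda_n}\mu\big(Q_xf_{n+1}\cdot\log f_n\big).
\]
For $x\in\Lambda_{n-1}$ we may replace $f_{n+1}$ by $f_n$. Since $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$, these sites contribute at most $-4D_n$.

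For $x\in\Lambda_n\setminus\Lambda_{n-1}$ we argue as in \cite[Section 2]{MST}. Fix the configuration in $\Lambda_n\setminus\{x\}$. Let $a,b$ be the two values of $f_n$, and let $a'\le a$, $b'\le b$ be the corresponding values of the marginal of $c_xf_{n+1}$ on $\Lambda_n$. The contribution of $x$ is the mean of $-q(1-q)(a'-b')\log(a/b)$. When this is positive, $z=|a'-b'|$ is at most $\min(a,b)$. Therefore, for any $\theta\ge0$,
\[
-(a'-b')\log\frac ab\le z\log\frac{a+b}z\le\theta z+e^{-\theta}(a+b).
\]
So $x$ contributes at most
\begin{equation}\label{eq:flux}
\theta\,\|Q_xf_{n+1}\|_1+e^{-\theta}.
\end{equation}

Set $w_n=e^{-n/k}$, $\mathcal H=\sum_{n=1}^Nw_nH_n$ and $\mathcal D=\sum_{n=1}^Nw_nD_n$. If $n>N-2k$ then $w_n\le\eps_m$, and we use \eqref{eq:flux} with $\theta=0$. If $n\le N-2k$ we use it with $\theta=m^2$ and apply Lemma \ref{lem:current}. By monotonicity of $D_{y,n}$ in $n$,
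\[
w_nD_{y,n+r}\le\frac{e^2}k\sum_{n'=n+r}^{n+r+k-1}w_{n'}D_{y,n'} .
\]
Each $y$ is used by at most $|\Lambda_r|$ sites $x$, and $2e^2m^3|\Lambda_r|\le k$. Summing over $n$ and $x$, we obtain for $t\ge s$
\[
\mathcal H'(t)\le-4\mathcal D(t)+\mathcal D(t-s)+\eps_m .
\]
Integrating gives
\[
3\int_s^{e^m}\mathcal D\le\mathcal H(s)+\int_0^s\mathcal D+\eps_m .
\]
Now $D_{r+1}\le e\mathcal D$, so the first statement follows from \eqref{eq:trivial}. If the initial law is $\mu$, the finite speed of propagation gives $\|f_n(t)-1\|_1\le\eps_m$ for $t\le s$ and $n\le N$. Then \eqref{eq:trivial} gives the second statement.
\end{proof}

\section{Long times}\label{sec:long}

Proposition \ref{prop:entropy} reaches times exponential in $m$. To pass to all times we use Lyapunov functions.

\begin{defn}
A function $u$ is \emph{$(m,\delta)$-superharmonic} if it depends only on $\Lambda_m$, takes values in $[0,1]$, and satisfies $\LL u\le\delta$ everywhere.
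\end{defn}

A priori, the mean of such a function could grow at rate $\delta$ forever. We first show that it grows only while entropy is being produced.

\begin{lem}\label{lem:onestep}
Let $m$ be large and $u$ be $(m,\delta)$-superharmonic. For every $\Lambda_{m^K}$-process and $t\le e^m$,
\[
\EE u(\eta(t))\le\EE u(\eta(0))+\delta m^K+e^{-m}.
\]
\end{lem}

\begin{proof}
The derivative of $\EE u(\eta(t))$ is $\EE\LL u(\eta(t))$, which is at most $\delta$. Apply Lemma \ref{lem:smooth} to $\phi=u$, with $\chi$ the positive part of $\psi$. Since $\psi\le\delta$, for $t\ge s$ the derivative is at most $2m\delta D_{r+1}(t-s)+\eps_m$. Integrate and use Proposition \ref{prop:entropy}.
\end{proof}

\begin{prop}\label{prop:persist}
Let $m$ be large, $u$ be $(m,\delta)$-superharmonic, and $M\ge m$. For every $\Lambda_{M^{K^2}}$-process and $t\le e^M$,
\[
\EE u(\eta(t))\le\EE u(\eta(0))+2\delta m^K+e^{-m/2}.
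\]
In particular, for the process on $\Z^d$ this holds for all $t$.
\end{prop}

\begin{proof}
Put $m_0=m$, $m_{j+1}=m_j^K$ and $t_j=e^{m_j}$. Put also $\delta_0=\delta$, $\delta_{j+1}=1/t_j$ and $\gamma_j=\delta_jm_{j+1}+e^{-m_j}$. We define $(m_j,\delta_j)$-superharmonic functions $u_j$, starting from $u_0=u$. Given $u_j$, let $v_j$ be the function of Lemma \ref{lem:value} for $V=\Lambda_{m_{j+1}}$, $\phi=u_j$, $\rho=0$, and set
\[
u_{j+1}=\frac1{t_j}\int_0^{t_j}v_j(t,\cdot)\dd t .
\]
Then $\LL u_{j+1}\le t_j^{-1}\int_0^{t_j}\partial_tv_j\le\delta_{j+1}$, as required. Moreover, $u_{j+1}\le u_j+\gamma_j$ by Lemma \ref{lem:onestep}.

Let $J$ be the least index with $m_J\ge M$, so that $m_{J+1}\le M^{K^2}$. For the given process define
\[
a_j=\sup_{t\le t_J}\EE u_j(\eta(t))-\EE u_j(\eta(0))\ge0 .
\]
Lemma \ref{lem:onestep} gives $a_J\le\gamma_J$. For $j<J$ it bounds the increase of $\EE u_j$ by $\gamma_j$ over any time interval of length at most $t_j$. So for $t_j<t\le t_J$ and $0\le t'\le t_j$,
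\[
\EE u_j(\eta(t))\le\EE u_j(\eta(t-t_j+t'))+\gamma_j\le\EE v_j\big(t',\eta(t-t_j)\big)+\gamma_j .
\]
Averaging over $t'$,
\[
\EE u_j(\eta(t))\le\EE u_{j+1}(\eta(t-t_j))+\gamma_j\le\EE u_j(\eta(0))+a_{j+1}+2\gamma_j .
\]
Hence $a_j\le a_{j+1}+2\gamma_j$, and $a_0\le2\sum_j\gamma_j\le2\delta m^K+e^{-m/2}$.
\end{proof}

Next we write any local observable, up to a time shift, as a difference of two such functions.

\begin{lem}\label{lem:comp}
Let $m$ be large and $\phi,\bar\phi$ be as in Lemma \ref{lem:smooth}. There is a function $U\ge0$ of the configuration in $\Lambda_{m^K}$, with $\mu(U)\le\eps_m$, such that each of the functions $u=U$, $U+\bar\phi$, $U-\bar\phi$ satisfies
\[
\EE u(\eta(t))\le\EE u(\eta(0))+e^{-m/2}
\]
for every $M\ge m^K$, every $\Lambda_{M^{K^2}}$-process and every $t\le e^M$.
\end{lem}

\begin{proof}
Let $v$ be the function of Lemma \ref{lem:value} for $V=\Lambda_{m^K}$, with terminal payoff $0$ and $\rho=|\psi|\le|\Lambda_m|$. By Lemma \ref{lem:smooth}(2) and Proposition \ref{prop:entropy}, for $t\le e^m$ we have $0\le v(t,\cdot)\le m^K$ and $\mu(v(t,\cdot))\le\eps_m$. Set $U=e^{-m}\int_0^{e^m}v(t,\cdot)\dd t$. Then $\LL U+|\psi|\le m^Ke^{-m}$, while $|\LL\bar\phi-\psi|\le\eps_m$. So $U$, $U+\bar\phi$ and $U+1-\bar\phi$, divided by $2m^K$, are $(m^K,e^{-m})$-superharmonic. Apply Proposition \ref{prop:persist}.
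\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For a stationary measure $D_{r+1}$ does not depend on time, so $D_{r+1}\le CsN^{d+1}e^{-m}$ by Proposition \ref{prop:entropy}. Since $D_n$ increases with $n$, letting $m\to\infty$ shows that $D_n=0$ for all $n$. This is detailed balance, so the measure is reversible.

Now take any initial law and a local function $\phi$ with values in $[0,1]$. Lemma \ref{lem:comp} applies from any starting time. Hence, for both $\EE U(\eta(t))$ and $\EE(U+\bar\phi)(\eta(t))$, the upper and lower limits as $t\to\infty$ differ by at most $e^{-m/2}$. By Lemma \ref{lem:smooth}(1), those of $\EE\phi(\eta(t))$ differ by at most $2e^{-m/2}+\eps_m$. As $m$ is arbitrary, $\EE\phi(\eta(t))$ converges.

Finally, let $M\ge m^K$ and consider a $\Lambda_{M^{K^2}}$-process whose initial law on $\Lambda_{m^K}$ is $\mu$. Let $\phi$ be as in Lemma \ref{lem:smooth}. For $t\le e^M$,
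\[
\pm\EE\bar\phi(\eta(t))\le\EE(U\pm\bar\phi)(\eta(t))\le\mu(U)\pm\mu(\phi)+e^{-m/2}.
\]
Using Lemma \ref{lem:smooth}(1) for $t\ge s$, and the finite speed of propagation for $t\le s$, we get
\begin{equation}\label{eq:island}
\big|\EE\phi(\eta(t))-\mu(\phi)\big|\le e^{-m/3}\qquad\text{for all }t\le e^M.
\end{equation}
The process on $\Z^d$ qualifies for every $M$. Taking $m=\lfloor n^{1/K}\rfloor$ gives the conclusion of Theorem \ref{thm:island} with $a=1/(2K)$.
\end{proof}

\section{FA2f in a finite box}\label{sec:box}

From now on the constraints are those of FA2f. Legal flips preserve the closure and can be reversed. So the components of $\LL^B$ are the level sets of $[\eta\cap B]$. On the component with closure $\beta$, the conditioned measure is $\mu^\beta$, and the boxes of $\beta$ evolve independently. Thus $\Trel(B)$ is the largest relaxation time of $\LL^A$ on $S_A$ over boxes $A\subseteq B$.

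\begin{prop}\label{prop:gap}
For every $\theta>0$ there is $C_\theta$ such that $\Trel(B)\le C_\theta|B|^\theta$ for all boxes $B$. In particular, \textup{(H)} holds.
\end{prop}

Write a box as $J\times F$, with $J$ an interval and $F\subset\Z^{d-1}$. Its \emph{layers} are the sets $\{i\}\times F$, and a layer is \emph{occupied} if it contains an infected site. Let $\mathcal N$ be the event that both end layers are occupied, and so is one of any two consecutive layers. A \emph{droplet} is an interval $I\subseteq J$ such that $I\times F$ is spanned. A spanned box satisfies $\mathcal N$. Conversely, if $\mathcal N$ holds and there is a droplet, the droplet grows layer by layer and the box is spanned.

\begin{lem}\label{lem:droplet}
Suppose that the sides of $F$ are at most $n$, and that $J$ has length $\ell\ge\log^4n$. Then $J$ contains a droplet with $\mu$-probability at least $1-e^{-c\sqrt\ell}$. The same holds after conditioning $\mu$ on any increasing event.
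\end{lem}

\begin{proof}
Let $I$ be an interval whose length is the smaller of $\lceil\sqrt\ell\,\rceil$ and the longest side of $F$. Let $a_1\ge a_2$ be the two longest sides of $A=I\times F$. Either $a_2=a_1$ or $a_2\ge\log^2a_1$, so $a_1(1-q)^{a_2}\le C$.

Place a corner of $A$ at $(1,\dots,1)$ and grow $A\cap[1,j]^d$ from it. To pass from $j$ to $j+1$ it suffices to find an infected site in each of at most $d$ disjoint faces, each of size at least $\min(j,a_2)$. Therefore
\[
\mu(S_A)\ge q\prod_{j<a_1}\big(1-(1-q)^{\min(j,a_2)}\big)^d\ge c .
\]
There are at least $c\sqrt\ell$ disjoint choices of $I$ in $J$, which proves the first statement. The second follows from the Harris inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
We bound the relaxation time on $S_R$ by induction on the volume of the box $R$. Let $R=[1,n]\times F$, where $n$ is the longest side. We may assume that $n$ is large, since finitely many shapes can be absorbed in $C_\theta$. Set $\ell=\lceil\log^4n\rceil$, and for $1\le i\le n$ let
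\[
W_i=\big([i-10\ell,i+10\ell]\cap[1,n]\big)\times F .
\]

Let $\mathcal B_i$ be the event that, for some component $J'\times F'$ of $[\eta\cap W_i]$, an interval of length $\ell$ in $J'$ contains no droplet of that component. By Lemma \ref{lem:droplet} and a union bound, $\Pi_{W_i}\One_{\mathcal B_i}\le\epsilon:=n^{d+1}e^{-c\sqrt\ell}$. So for every function $g$,
\begin{equation}\label{eq:hardy}
\mu(\One_{\mathcal B_i}g^2)\le2\|g-\Pi_{W_i}g\|^2+2\epsilon\|g\|^2 .
\end{equation}
Let $G\subseteq S_R$ be the event that $\mathcal N$ holds for $R$ and every interval of length $3\ell$ contains a droplet of $R$.

\begin{claim}\label{cl:defect}
$S_R\setminus G\subseteq\bigcup_i\mathcal B_i$.
\end{claim}

\begin{proof}
Suppose that $\eta\in S_R$ and no $\mathcal B_i$ occurs. Let $X\supseteq\eta\cap R$ be the union of the spanned boxes in $R$ whose first side is at most $\ell+2$. We show that $X$ is stable.

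If $x$ has two neighbors in $X$, it belongs to a component $J'\times F'$ of $[\eta\cap W_{x_1}]$. If $|J'|\le\ell$ then $x\in X$. Otherwise take an interval of length $\ell$ in $J'$ containing $x_1$. It contains a droplet of the component. Adding at most one layer on each side makes its end layers occupied, and so produces a spanned box containing $x$. Again $x\in X$.

Hence $X=R$. Let $J$ be an interval of length $\ell$ and $i\in J$. Then $J\times F\subseteq[\eta\cap W_i]$, so $J\times F$ lies in a component with cross section $F$. Therefore $J$ contains a droplet of $R$, and $\eta\in G$.
\end{proof}

Let $\pi=\mu(\cdot\,|\,\mathcal N)$ on $R$, and $b=\lceil2q^{-2}\rceil$. Let $\pi_i$ and $\Var_{\pi_i}$ be the conditional mean and variance under $\pi$ given all layers outside $I_i=[i-b,i+b]\cap[1,n]$.

\begin{claim}\label{cl:blocks}
$\Var_\pi h\le\sum_i\pi(\Var_{\pi_i}h)$ for every $h$.
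\end{claim}

\begin{proof}
Resample each block $I_i$ at rate $1$, and use path coupling with the number of differing layers as the distance. Suppose that two configurations differ in one layer. At least $b+1$ blocks contain this layer and erase the disagreement. At most two blocks have it on their boundary. In such a block, reveal the layers in turn, moving away from the disagreement. Whatever has been revealed, the next layer is occupied with probability at least $q$. As soon as it is occupied in both copies, it and all further layers can be chosen equal. So on average at most $q^{-2}$ disagreements are created. The distance thus contracts at rate at least $b+1-2q^{-2}\ge1$, which bounds the spectral gap from below \cite[Theorems 13.1 and 14.6]{LP}.
\end{proof}

Let $g$ vanish outside $S_R$. Subtracting a constant on $S_R$, we may assume that $\mu(g\One_G)=0$. We apply Claim \ref{cl:blocks} to $h=g\One_G$. Let $E_i$ be the event that every interval of length $\ell$ in $[i-5\ell,i+5\ell]\cap[1,n]\setminus I_i$ contains a droplet of $R$. It does not depend on the layers in $I_i$.

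On $G$, the closure $[\eta\cap W_i]$ consists of all layers between the first and the last occupied layer of $W_i$. This has two consequences. First, $G\setminus E_i\subseteq\mathcal B_i$. Second, on $E_i$, resampling $I_i$ under $\pi_i$ preserves $G$, and on $G$ it preserves $[\eta\cap W_i]$ and hence $\Pi_{W_i}g$. Treating $E_i$ and its complement separately,
\[
\Var_{\pi_i}(g\One_G)\le\pi_i\big((g-\Pi_{W_i}g)^2+\One_{\mathcal B_i}g^2\big).
\]
Claims \ref{cl:defect} and \ref{cl:blocks}, followed by \eqref{eq:hardy}, now give
\[
\|g\|^2\le\sum_i\Big(\|g-\Pi_{W_i}g\|^2+2\mu(\One_{\mathcal B_i}g^2)\Big)
\le5\sum_i\|g-\Pi_{W_i}g\|^2+4n\epsilon\|g\|^2 .
\]
For large $n$ we have $4n\epsilon\le1/2$. Each site lies in at most $21\ell$ of the boxes $W_i$, and $c^{W_i}_x\le c^R_x$. So the relaxation time on $S_R$ is at most
\[
210\,\ell\,\max_i\Trel(W_i)\le210\,\ell\,C_\theta\big(21\ell|R|/n\big)^\theta\le C_\theta|R|^\theta,
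\]
provided $n$ exceeds a constant depending only on $\theta$, $d$ and $q$.
\end{proof}

Theorem \ref{thm:island} follows from Proposition \ref{prop:gap} and Theorem \ref{thm:general}.

\section{FA2f on $\Z^d$}\label{sec:lattice}

\begin{lem}\label{lem:limits}
The measures of Definition \ref{def:mubeta} are well defined, and $[\eta]=\beta$ holds $\mu^\beta$-almost surely. If finite stable sets $\beta_n$ increase to $\beta$, then $\mu^{\beta_n}\to\mu^\beta$ weakly.
\end{lem}

\begin{proof}
Each component $A$ of $\beta$ is an increasing union of components $A_n$ of $\beta_n$, so it suffices to treat one box. The case of finite $A$ is trivial.

Suppose that $A$ has exactly one infinite side, so that $A_n=J_n\times F$ for large $n$. By the coupling in Claim \ref{cl:blocks}, a boundary condition at distance $j$ affects a layer with probability at most $(1-q^2)^j$. Hence the measures $\mu(\cdot\,|\,\mathcal N)$ on $A_n$ converge. By Lemma \ref{lem:droplet} they give $S_{A_n}$ a probability tending to $1$, so $\mu^{A_n}$ has the same limit. The same lemma shows that the limit almost surely has a droplet, and then $[\eta]=A$.

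Suppose that $A$ has two infinite sides, and fix a finite box $\Lambda\subset A$. Let $E_j$ be the event that the infected sites of $A\cap\Lambda_j\setminus\Lambda$ have closure $A\cap\Lambda_j$. Cut $A\cap\Lambda_j$ into layers along an infinite side; each layer has at least $j/2$ sites when $j$ is large. With $\mu$-probability tending to $1$, there is a droplet away from $\Lambda$ and every layer has an infected site outside $\Lambda$. So $\mu(E_j)\to1$, which gives $[\eta]=A$ almost surely. Now let $A_n\supseteq A\cap\Lambda_j$. The Harris inequality gives $\mu^{A_n}(E_j)\ge\mu(E_j)$. On $E_j$ the event $S_{A_n}$ does not depend on $\Lambda$, so $\mu^{A_n}(\cdot\,|\,E_j)$ has marginal $\mu$ on $\Lambda$. Thus $\mu^{A_n}\to\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stat}]
For finite $\beta$ the measure $\mu^\beta$ is reversible. By Lemma \ref{lem:limits} so is every $\mu^\beta$, and hence every mixture.

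Conversely, let $\nu$ be stationary. We saw in the proof of Theorem \ref{thm:general} that $D_n=0$ for all $n$. By \eqref{eq:poinc}, $f_n$ is then constant on the components of $\LL^{\Lambda_n}$. So for a local function $f$ and large $n$,
\[
\nu(f)=\int\mu^{[\eta\cap\Lambda_n]}(f)\,\nu(\mathrm d\eta).
\]
Since $[\eta\cap\Lambda_n]$ increases to $[\eta]$, Lemma \ref{lem:limits} gives $\nu=\int\mu^{[\eta]}\,\nu(\mathrm d\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Let $\nu_\eta$ be the limiting law of the process started at $\eta$. It exists by Theorem \ref{thm:general}, and it is stationary by the Feller property. For local $f$ the process $\nu_{\eta(t)}(f)$ is a bounded martingale. It therefore converges in $L^1$ to $\nu_\infty(f)$, where $\nu_\infty$ is a random stationary measure with mean $\nu_\eta$.

Let $\phi,\bar\phi,U$ be as in Lemma \ref{lem:comp}. Applying that lemma to $U\pm\bar\phi$ from a configuration $\sigma$, and letting $t\to\infty$,
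\[
|\nu_\sigma(\phi)-\bar\phi(\sigma)|\le U(\sigma)-\nu_\sigma(U)+e^{-m/2}+\eps_m .
\]
For $\sigma=\eta(t)$, the mean of $U(\sigma)-\nu_\sigma(U)$ is $\EE_\eta U(\eta(t))-\nu_\eta(U)$, which tends to $0$. Thus
\begin{equation}\label{eq:path}
\limsup_{t\to\infty}\EE_\eta\big|\bar\phi(\eta(t))-\nu_\infty(\phi)\big|\le2e^{-m/2}.
\end{equation}
The variables $\phi(\eta(t+s))-\EE[\phi(\eta(t+s))\,|\,\mathcal F_t]$ are bounded, and are orthogonal at times more than $s$ apart. So their time average tends to $0$ in $L^2$. Combine this with Lemma \ref{lem:smooth}(1) and \eqref{eq:path}, and let $m\to\infty$. We find that the time average of every local $f$ converges in $L^1$ to $\nu_\infty(f)$.

It remains to show that $\nu_\infty$ is a single $\mu^\beta$. Averaging \eqref{eq:path} over time gives
\[
\EE_\eta\,\nu_\infty\big(|\bar\phi-\nu_\infty(\phi)|\big)\le2e^{-m/2}.
\]
Write $\nu_\infty=\int\mu^\beta\lambda(\mathrm d\beta)$ by Theorem \ref{thm:stat}. Each $\mu^\beta$ is stationary, so $|\mu^\beta(\bar\phi)-\mu^\beta(\phi)|\le\eps_m$. Jensen's inequality and $m\to\infty$ then give
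\[
\EE_\eta\int|\mu^\beta(\phi)-\nu_\infty(\phi)|\,\lambda(\mathrm d\beta)=0 .
\]
So almost surely $\nu_\infty=\mu^{\beta_\infty}$ for some stable set $\beta_\infty$. Sites outside $[\eta]$ are never infected, hence $\beta_\infty\subseteq[\eta]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quench}]
For an initial law $\nu$, write $\bar\nu$ for the limiting law. We first show that if $\nu$ has finite energy with constant $p$, then every axis-parallel segment $I$ of $2j+1$ sites satisfies
\begin{equation}\label{eq:segment}
\bar\nu\big([\eta]\cap I=\emptyset\big)\le j^{-2}\qquad\text{for }j\ge j_0(p,q,d).
\end{equation}

Fix a large $m$ with $e^{-m/3}\le q/2$. Let $M=\lfloor j^{1/(2K^2)}\rfloor$ and $V=\Lambda_{M^{K^2}}$. Let $w$ be the average over $t\in[0,e^M]$ of the function of Lemma \ref{lem:value} with $\phi=\One_{\{0\notin\eta\}}$ and $\rho=0$. Then $\LL w\le e^{-M}$, and $w(\eta)=1$ whenever $0\notin[\eta]$. By \eqref{eq:island}, the $\mu$-average of $w$ over the sites of $\Lambda_{m^K}$ is at most $1-q/2$, whatever the other sites are. Finite energy then shows that the conditional $\nu$-average of $w$ over these sites is at most $1-\kappa$, with $\kappa>0$ independent of $j$.

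Let $u$ be the product of $\lfloor\sqrt j/2\rfloor$ translates of $w$ with disjoint supports, centered on $I$ and contained in the cube of radius $j$ around its midpoint. Up to a translation, $u$ is $(j,je^{-M})$-superharmonic. It equals $1$ when $[\eta]\cap I=\emptyset$. Proposition \ref{prop:persist} gives
\[
\bar\nu(u)\le(1-\kappa)^{\lfloor\sqrt j/2\rfloor}+2j^{K+1}e^{-M}+e^{-j/2},
\]
which proves \eqref{eq:segment}.

Now let $\nu$ be as in the statement, and obtain $\nu_n$ from $\nu$ by resampling $\Lambda_n$ according to $\mu$. These laws have finite energy with a common constant. Suppose that $[\eta]$ contains $\Lambda_{j_1}$ and, for every $j\ge j_1$, meets a central segment of $2j+1$ sites in each face of $\Lambda_{j+1}$. Then $[\eta]=\Z^d$. By Theorem \ref{thm:island}, the first condition has $\bar\nu_n$-probability tending to $1$ as $n\to\infty$, since $[\eta]=\Z^d$ holds $\mu$-almost surely. By \eqref{eq:segment}, the second fails with probability at most $C/j_1$. As $j_1$ is arbitrary, $\nu_n(h)\to1$ for $h(\eta)=\PP_\eta(\beta_\infty=\Z^d)$.

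The function $h$ is translation invariant, so it agrees $\nu$-almost surely with a tail measurable function \cite[Proposition 14.9]{Geo}. Since $\nu_n\ll\nu$ and the two laws agree outside $\Lambda_n$, we have $\nu_n(h)=\nu(h)$. Thus $\nu(h)=1$.
\end{proof}

\section{Questions}
\begin{itemize}
\item Is $\beta_\infty=[\eta]$ almost surely for every initial configuration, or can part of the closure escape to infinity?
\item Does (H) hold almost surely for FA2f on $\Z^d$ with a small density of immune sites? Theorem \ref{thm:general} would then describe the long time behavior of the model of \cite{SS} from any initial state.
\item For FA$k$f with $k\ge3$ the stable sets are no longer unions of boxes, and we expect (H) to fail at small $q$. Are all stationary measures still reversible?
\item Is the error in Theorem \ref{thm:island} exponentially small in $n$?
\end{itemize}

\end{document}
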